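\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\bf #1}}

\begin{document}

\title[Sharp threshold for analytic perturbations]{Sharp stability threshold of Couette flow for analytic perturbations in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the stability threshold of the Couette flow for the 2D Navier--Stokes equations in $\R^2$ is of order $1/\log(1/\nu)$ for analytic, integrable vorticity perturbations. Below a small multiple of this amplitude, enhanced dissipation and inviscid damping hold for all time, uniformly in the viscosity $\nu$. Above a large multiple, both fail for a Gaussian. The largest amplitude previously allowed in the whole plane was $\nu^{\frac13+}$, in Sobolev spaces.

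The stability proof has two ingredients. The first is a bound on the vorticity that is uniform in the horizontal frequency, which turns the Orr resonance into the integral of a Poisson kernel. The second is a coordinate that is advected and diffused like the vorticity, and so follows the thin layer in which the vorticity concentrates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Navier--Stokes equations in $\R^2$ with viscosity $0<\nu\le\frac12$,
\[
\pa_tV-\nu\Delta V+V\cdot\nabla V+\nabla\Pi=0,\qquad \operatorname{div}V=0,
\]
near the Couette flow $(y,0)$. With $u=V-(y,0)$ and $\omega=\pa_yu_1-\pa_xu_2$, they become
\begin{equation}\label{eq:main}
\left\{\begin{array}{l}
\pa_t\omega-\nu\Delta\omega+y\pa_x\omega+u\cdot\nabla\omega=0,\\
u=(\pa_y,-\pa_x)\Delta^{-1}\omega,\\
\omega|_{t=0}=\omega_\ini .
\end{array}\right.
\end{equation}
Data in $L^1\cap L^\infty$ generate a unique global solution in that class, by classical arguments. Liu--Zhang--Zhao \cite{LZZ} treat $L^1$ data as well, and study the eventual approach to a linear diffusive profile. The transition threshold problem \cite{BGM} is quantitative:

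\smallskip
\emph{How large may $\omega_\ini$ be, in a given norm and in terms of $\nu$, if the solution is to keep the enhanced dissipation and inviscid damping of the linearized equation, with constants independent of $\nu$?}
\smallskip

When the answer is $\nu^\gamma$, one calls $\gamma$ the threshold exponent.

For $\T\times\R$, Bedrossian--Masmoudi--Vicol \cite{BMV}, building on \cite{BM}, proved that the amplitude can be independent of $\nu$ for Gevrey perturbations of class less than $2$. This covers analytic perturbations.

For $\R\times\R$, the known results concern Sobolev spaces. Arbon--Bedrossian \cite{AB} reached the amplitude $\nu^{\frac12}(1+\log^{\frac12}\frac1\nu)^{-1}$. Li--Liu--Zhao \cite{LLZ} proved stability when
\[
\big\|\langle D_x,D_y\rangle^6\langle D_x^{-1}\rangle^4\omega_\ini\big\|_{L^2}
+\big\|\langle D_x,D_y\rangle^5\langle D_x^{-1}\rangle^4\omega_\ini\big\|_{L^1}\le\nu^{\frac13+\delta},
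\]
and Chen--Wang--Yang \cite{CWY} obtained the exponents $\{\frac13+,\frac23+\}$ for the Boussinesq system. As explained in \cite{LLZ}, the echo cascade on $\R^2$ does not stop by itself, and viscosity is used to stop it. We know of no result in the literature on $\R^2$ with an exponent below $\frac13$, at any regularity.

This leaves the question of whether the theorem of \cite{BMV} holds in the whole plane. For analytic data we show that it fails, and by exactly one logarithm. For $\lambda>0$ put
\[
\|f\|_{\mathcal A_\lambda}=\|f\|_{L^1}+\sup_{k,\eta}e^{\lambda(|k|+|\eta|)}|\hat f(k,\eta)|.
\]

\begin{Thm}\label{thm:main}
For each $\lambda>0$ there are $c,C>0$ with the following property. If $0<\nu\le\frac12$ and
\begin{equation}\label{eq:data}
\ep:=\|\omega_\ini\|_{\mathcal A_\lambda}\le\frac{c}{\log(1/\nu)},
\end{equation}
then the solution of \eqref{eq:main} satisfies, for all $t\ge0$ and $1\le p\le\infty$,
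\begin{gather}
\|\omega(t)\|_{L^p}\le C\ep\big(\langle\nu t^3\rangle\langle\nu t\rangle\big)^{-\frac12(1-\frac1p)},\label{eq:ED}\\
\frac{\|u_1(t)\|_{L^\infty}}{\log(2+t)}+\|u_2(t)\|_{L^\infty}\le\frac{C\ep}{1+t}.\label{eq:ID}
\end{gather}
\end{Thm}

\begin{Thm}\label{thm:sharp}
Let $\phi\ge0$ be a nonzero Schwartz function. There is $K=K(\phi)>0$ such that, for $0<\nu\le\frac12$ and $0<\ep\le1$, the solution with $\omega_\ini=\ep\phi$ satisfies
\[
\min\big\{\|\omega(t)\|_{L^2},\,\|u(t)\|_{L^\infty}\big\}\ge e^{-K/\ep},\qquad 0\le t\le\nu^{-1}.
\]
In particular, if $\ep\ge4K/\log(1/\nu)$, both norms are at least $\nu^{\frac14}$ at time $\nu^{-1}$.
\end{Thm}

\begin{Rem}
At time $\nu^{-1}$, \eqref{eq:ED} and \eqref{eq:ID} would give $\|\omega\|_{L^2}\lesssim\nu^{\frac12}$ and $\|u\|_{L^\infty}\lesssim\nu\log\frac1\nu$. A Gaussian belongs to every $\mathcal A_\lambda$. So \eqref{eq:data} is sharp up to the value of $c$, and above the threshold both estimates fail by a power of $\nu$. No vanishing at $k=0$ is assumed, and the circulation may be nonzero.

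Theorem \ref{thm:main} uses analyticity in an essential way. It does not improve the Sobolev threshold, and we leave the non-analytic Gevrey classes open.
\end{Rem}

\begin{Rem}
Our argument is related to the treatment of continuous horizontal frequencies in \cite{CWY,LLZ}, which develops an idea of Wei--Zhang \cite{WZ}. Those papers control the low horizontal frequencies, in part through an $L^1$ condition. They then integrate the Orr resonance in the horizontal frequency, which produces the Poisson kernel behind their multiplier $\mathcal M_3$.

We use a similar low-frequency control, together with a subadditive weight for enhanced dissipation like theirs, and a Poisson kernel also appears in our velocity estimate. One difference is that we propagate the $L^\infty_k$ bound for the whole solution, as \cite{AB} does at amplitude about $\nu^{\frac12}$. The kernel can then be used at each fixed time; see Section \ref{sec:vel}.
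\end{Rem}

\begin{Rem}
Heuristically, the vorticity fills a layer around $y=x/t$ of thickness $t^{-1}+\sqrt{\nu t}$, and the nonlinearity displaces this layer by about $\ep$. For $\ep\gg\nu^{\frac13}$ the displacement exceeds the thickness, so a perturbation of the Kelvin solution is not adequate. We therefore use as coordinates $x$ and a label that solves the vorticity equation. Nonlinear coordinates for Couette flow go back to \cite{BM}, semi-Lagrangian coordinates to Zakharov \cite{Za}, and diffusing labels to Constantin \cite{Co}. The shrinking radius of analyticity is the usual Cauchy--Kovalevskaya device. For the use of Fourier $L^1$ norms, compare \cite{DR,LL}.
\end{Rem}

\begin{Rem}
For the Euler equations in $\R^2$, Guo--Luo \cite{GL} used conservation of the Hamiltonian to show that perturbations of one sign stay confined and are not damped. Theorem \ref{thm:sharp} is a short viscous version of that mechanism. The main contribution here is Theorem \ref{thm:main}.
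\end{Rem}

\subsection{The progress for periodic perturbations}
We list for comparison some results for $\T\times\R$:
\begin{itemize}
\item for vorticity in Sobolev spaces, $\gamma\le\frac12$ \cite{BVW}, improved to $\gamma\le\frac13$ in \cite{MZ,WZ};
\item for vorticity in Gevrey-$\frac1s$ with $s\le\frac12$, $\gamma\le\frac{1-2s}{3(1-s)}$ \cite{LMZ};
\item for vorticity in Gevrey-$\frac1s$ with $s>\frac12$, $\gamma=0$ with no logarithmic loss \cite{BMV}.
\end{itemize}

\subsection{Two stability mechanisms}
The linearization of \eqref{eq:main} is solved by Kelvin's formula
\[
\hat\omega(t,k,\eta-kt)=\hat\omega_\ini(k,\eta)\,e^{-\nu\int_0^t(k^2+(\eta-ks)^2)\,ds}.
\]

\subsubsection{Enhanced dissipation}
For $t\ge1$ the exponent is comparable to $-\nu t^3k^2-\nu t\eta^2$. Integration in $k$ and $\eta$ gives the rate in \eqref{eq:ED}, which is thus the linear one.

\subsubsection{Inviscid damping}
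At every time, the frequencies $k\approx\eta/t$ are at their Orr critical time. Their total effect is measured by
\[
\int_\R\frac{dk}{k^2+(\eta-kt)^2}=\frac\pi{|\eta|}.
\]
If $\hat\omega$ is bounded in $k$, this gives $u_2=O(\ep/t)$, in place of the periodic rate $\ep/t^2$. Viscosity improves this rate only after time $\nu^{-1}$. The time integral of $u_2$ is therefore of size $\ep\log\frac1\nu$, which is the quantity restricted in \eqref{eq:data}.

\subsection{Some notations and outlines}
\begin{itemize}
\item $\hat f(k,\eta)$ is the Fourier transform in both space variables, and $\langle s\rangle=(1+s^2)^{1/2}$.
\item $A\lesssim B$ means $A\le CB$, where $C$ depends only on $\lambda$.
\item The subscripts $z$ and $v$ denote partial derivatives, and $*$ denotes convolution in $\eta$.
\end{itemize}
Section \ref{sec:proof} reduces Theorem \ref{thm:main} to three propositions, which are proved in Sections \ref{sec:lin}, \ref{sec:vel} and \ref{sec:non}. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

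\section{The proof of the main theorem}\label{sec:proof}

\subsection{Construction of the coordinates}
Let $\tau=1+t$ and
\[
D=\pa_v-\tau\pa_z,\qquad\nabla_L=(\pa_z,D),\qquad\Delta_L=\pa_z^2+D^2 .
\]
For a function $h(t,z,v)$, consider
\[
(x,y)=\Phi_t(z,v)=\big(z+\tau v,\ v+h(t,z,v)\big).
\]
Its Jacobian is $J=1+j$, where $j=Dh$. In these variables,
\begin{equation}\label{eq:chain}
\pa_y=J^{-1}D,\qquad\pa_x=\pa_z-h_zJ^{-1}D .
\end{equation}
So the second-order part of $\Delta$ is $\Delta_L+a\cdot\nabla_LD$, where
\[
a=(a_1,a_2)=\Big(-\frac{2h_z}{J},\ \frac{1+h_z^2}{J^2}-1\Big).
\]
Our unknowns are $h$, $P=J\,\omega\circ\Phi_t$ and $U=u\circ\Phi_t$. We set
\[
b=\frac{h+U_1}\tau,\qquad\{f,h\}=jf_z-h_zDf=\frac1\tau\big(jf_v-h_vDf\big).
\]
We shall solve
\begin{equation}\label{eq:sys}
\left\{\begin{array}{l}
\pa_th+b(1+h_v)-\nu\Delta_Lh-\nu a\cdot\nabla_Lj=U_2,\\[2pt]
\cN P:=\pa_tP+\pa_v(bP)-\nu\Delta_LP-\nu D(a\cdot\nabla_LP)=0,\\[2pt]
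h|_{t=0}=0,\qquad P|_{t=0}=P_\ini:=\omega_\ini(z+v,v),
\end{array}\right.
\end{equation}
together with
\begin{equation}\label{eq:ell}
DU_1-\pa_zU_2=P+\{U_2,h\},\qquad\pa_zU_1+DU_2=-\{U_1,h\}.
\end{equation}

\begin{Lem}\label{lem:coord}
\emph{(i)} The second equation of \eqref{eq:ell} implies
\begin{equation}\label{eq:id}
D\big(U_2-b(1+h_v)\big)=h_z-\pa_v(bJ).
\end{equation}
\emph{(ii)} Let $(h,P,U)$ be a real solution of \eqref{eq:sys}--\eqref{eq:ell} with $|j|\le\frac12$. Suppose that $h,P,U$ and all their spatial derivatives are bounded on bounded time intervals, and that $U(t)$ tends to zero at infinity. Then $\Phi_t$ is a diffeomorphism, and
\[
\omega=(P/J)\circ\Phi_t^{-1},\qquad u=U\circ\Phi_t^{-1}
\]
is the solution of \eqref{eq:main}. Moreover $\|\omega(t)\|_{L^1}\le\|\omega_\ini\|_{L^1}$.
\end{Lem}

\begin{proof}
(i) Substituting $U_1=\tau b-h$ in $DU_2=-J\pa_zU_1+h_zDU_1$ gives
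\[
DU_2=h_z-\tau Jb_z+\tau h_zDb.
\]
Subtract $D(b(1+h_v))=(1+h_v)Db+bJ_v$. Then \eqref{eq:id} follows from $1+h_v-\tau h_z=J$ and $Db+\tau b_z=b_v$.

(ii) For fixed $x$, the map $v\mapsto v+h(t,x-\tau v,v)$ has derivative $J\in[\frac12,\frac32]$. Hence $\Phi_t$ is a diffeomorphism. By \eqref{eq:sys}, the functions $h,P$ and their spatial derivatives are locally Lipschitz in time, which justifies the computations below.

In the new variables, $\cL=\pa_t+(y+u_1)\pa_x+u_2\pa_y-\nu\Delta$ has the form
\[
\cL=\pa_t+\alpha\pa_z+\beta\pa_v-\nu\Delta_L-\nu a\cdot\nabla_LD
\]
for some functions $\alpha,\beta$. Apply both expressions to $x=z+\tau v$ and to $y=v+h$, and use the equation for $h$. This gives
\[
\alpha+\tau(\beta-b)=0,\qquad h_z\alpha+(1+h_v)(\beta-b)=0.
\]
The determinant is $J$, so $\alpha=0$ and $\beta=b$.

Next apply $D$ to the equation for $h$. Since $D\pa_th=\pa_tj+h_z$, \eqref{eq:id} yields $\cN J=0$. For any $F$, the product rule gives
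\[
\cN(JF)=F\,\cN J+J\,\cL F-\nu(c_1F_z+c_2DF),
\]
where
\[
c_1=2J_z+D(a_1J),\qquad c_2=a_1J_z+J^{-1}D\big((1+a_2)J^2\big).
\]
Both vanish, because $J_z=Dh_z$. Taking $F=P/J$, we obtain $\cL\omega=0$.

Thus $\omega$ is the bounded solution of a linear advection--diffusion equation with data $\omega_\ini$ and a Lipschitz drift. By \eqref{eq:chain}, the equations \eqref{eq:ell} say that $\pa_yu_1-\pa_xu_2=\omega$ and $\operatorname{div}u=0$. So the drift is divergence free, and the $L^1$ norm does not increase. Since $u$ vanishes at infinity, Liouville's theorem shows that it is given by the Biot--Savart law.
\end{proof}

\subsection{Construction of the multipliers}
The symbol of $\nabla_L$ is $i\xi(t)$, where $\xi(t)=(k,\eta-k\tau)$. Put $\sigma=\lambda/4$ and
\[
\Lambda(t,k,\eta)=\Big(\sigma^2k^2+\nu\int_0^t|\xi(s)|^2\,ds\Big)^{1/2}.
\]
This is a seminorm in $(k,\eta)$, hence subadditive. For $t\ge1$,
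\begin{equation}\label{eq:low}
\int_{t/2}^t|\xi(s)|^2ds\ge\frac t2\Big(\eta-k\big(1+\tfrac{3t}4\big)\Big)^2+\frac{t^3k^2}{96}\gtrsim t\eta^2+t^3k^2 .
\end{equation}
Define
\begin{gather*}
\theta(t)=(1+\nu t)^{-\frac18},\qquad\kappa(t)=\frac{\theta(t)}\tau,\qquad L=\int_0^\infty\kappa\,dt,\\
r(t)=\sigma\Big(1-\frac1L\int_0^t\kappa\,ds\Big).
\end{gather*}
Then $\theta\ge\tau^{-\frac18}$, the function $\tau\theta$ increases, and $1\le L\lesssim\log\frac1\nu$. The radius $r$ is positive and decreasing, and
\begin{equation}\label{eq:CK}
\int_0^t|\eta|\kappa(s)e^{-r(s)|\eta|}\,ds\le\frac L\sigma\,e^{-r(t)|\eta|}.
\end{equation}
We also use the majorants
\[
m(\eta)=|\eta|^{-\frac12}\langle\eta\rangle^{-\frac52},\qquad n(\eta)=|\eta|^{-\frac14}\langle\eta\rangle^{-\frac{11}4}.
\]
They satisfy $\langle\eta\rangle^{-3}\le n\le m$. Splitting each integral according to which of the two frequencies is larger, one finds
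\begin{equation}\label{eq:conv}
m*m\lesssim m,\qquad m*n\lesssim\langle\eta\rangle^{-3},\qquad m*\big(|\cdot|^{\frac12}n\big)\lesssim|\eta|^{\frac12}m .
\end{equation}

For $f(t,z,v)$ and $1\le q\le\infty$, let $[f]_q(t,\eta)=\|e^\Lambda\hat f\|_{L^q_k}$. Subadditivity and Young's inequality give
\begin{equation}\label{eq:Young}
[fg]_q\lesssim[f]_1*[g]_q .
\end{equation}
With essential suprema taken over $t\ge0$ and $\eta\in\R$, set
\begin{gather*}
\|f\|_{W^p}=\sup\frac{e^{r(t)|\eta|}}{m(\eta)}\big\|[f]_1(\cdot,\eta)\big\|_{L^p(0,t)},\qquad p=1,2,\infty,\\
\|f\|_X=\|f\|_{W^\infty}+\|\nu\Delta_Lf\|_{W^1},\qquad
\|f\|_Y=\sup\frac{e^{r(t)|\eta|}}{\theta(t)n(\eta)}[f]_\infty(t,\eta).
\end{gather*}
Here $W^p$ does not denote a Sobolev space. The norms $\widetilde W^p$ and $\widetilde X$ are obtained by replacing $m(\eta)$ with $\tau\theta(t)m(\eta)$. By the monotonicity of $r$ and $\tau\theta$,
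\[
\|f\|_{W^\infty}=\sup\frac{e^{r(t)|\eta|}}{m(\eta)}[f]_1(t,\eta),\qquad\|\tau f\|_{\widetilde W^\infty}=\|f/\theta\|_{W^\infty}.
\]
Finally, $\cH$ and $\cP$ are the complex Banach spaces with norms
\[
\|h\|_\cH=\|\tau h\|_{\widetilde X}+L^{-1}\big(\|h_v\|_X+\|Dh\|_X\big),\qquad\|P\|_\cP=\|P\|_X+\|P\|_Y .
\]
Since $\tau h_z=h_v-j$, we have
\begin{equation}\label{eq:geo}
\|j\|_X+\|h_v\|_X+\|h_z\|_X\le2L\|h\|_\cH .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
We need three propositions. The first concerns the linear part $P^{\rm L}$, defined by $(\pa_t-\nu\Delta_L)P^{\rm L}=0$ and $P^{\rm L}(0)=P_\ini$.

\begin{Prop}\label{prop:lin}
We have $\|P^{\rm L}\|_\cP\lesssim\ep$.
\end{Prop}

\begin{Prop}\label{prop:vel}
There is $\delta_0=\delta_0(\lambda)>0$ such that, for $L\|h\|_\cH<\delta_0$ and $P\in\cP$, the system \eqref{eq:ell} has a solution $U=U[h,P]$ with
\[
\Big\|\frac{\tau\,U_1}{\log(1+\tau)}\Big\|_{W^\infty}+\Big\|\frac{U_2}\kappa\Big\|_{W^\infty}\lesssim\|P\|_\cP .
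\]
In this norm, $U$ is linear in $P$ and holomorphic in $h$. It is real if $h$ and $P$ are real.
\end{Prop}

Given $(h,P)$, let $U=U[h,P]$, and let $j,a,b$ be as above. Define $\Gamma(h,P)=(h',P')$ by $h'(0)=0$, $P'(0)=P_\ini$ and
\begin{align}
\big(\pa_t+\tau^{-1}-\nu\Delta_L\big)h'&=U_2-\frac{U_1}\tau-bh_v+\nu a\cdot\nabla_Lj,\label{eq:h'}\\
(\pa_t-\nu\Delta_L)P'&=-\pa_v(bP)+\nu D(a\cdot\nabla_LP).\label{eq:P'}
\end{align}
A fixed point of $\Gamma$ solves \eqref{eq:sys}--\eqref{eq:ell}.

\begin{Prop}\label{prop:non}
Write $N=\|h\|_\cH+\|P\|_\cP$. After decreasing $\delta_0$, the map $\Gamma$ is holomorphic from $\{LN<\delta_0\}$ to $\cH\times\cP$. For some $C_1=C_1(\lambda)\ge1$,
\[
\|P'-P^{\rm L}\|_\cP\le C_1LN^2,\qquad\|h'\|_\cH\le C_1\|P\|_\cP+C_1LN^2 .
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $w=(h,P)$, put $\|w\|_*=(4C_1)^{-1}\|h\|_\cH+\|P\|_\cP$. We have $\Gamma(0)=(0,P^{\rm L})$, and Proposition \ref{prop:non} gives
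\[
\|\Gamma(w)-\Gamma(0)\|_*\le\Big(\frac14+32C_1^3L\|w\|_*\Big)\|w\|_* .
\]
Let $R=c_1/L$, with $c_1=c_1(\lambda)$ small. On the ball $\|w\|_*<R$, the map $\Gamma$ is defined and $\|\Gamma(w)-\Gamma(0)\|_*\le R/3$. By Cauchy's estimate, $\Gamma$ has Lipschitz constant at most $\frac12$ on the ball $\|w\|_*\le R/3$.

If $c$ in \eqref{eq:data} is small, Proposition \ref{prop:lin} gives $\|\Gamma(0)\|_*\le R/6$. The iterates of $0$ are real and converge to a fixed point, which satisfies
\[
\|h\|_\cH+\|P\|_\cP\lesssim\ep .
\]

By \eqref{eq:geo}, $\|j\|_{L^\infty}\lesssim L\ep$, so $|j|\le\frac12$ for small $c$. The Fourier transforms of $h,P,U$ are integrable against $e^{\sigma|k|+r(t)|\eta|}$. Hence Lemma \ref{lem:coord} applies, and Proposition \ref{prop:vel} gives \eqref{eq:ID}.

For the vorticity, the $Y$ bound yields
\[
\|\omega(t)\|_{L^\infty}\le2\|P(t)\|_{L^\infty}\lesssim\ep\,\theta(t)\iint e^{-\Lambda}n(\eta)\,dk\,d\eta .
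\]
This is $O(\ep)$ for $t\le1$. For $t\ge1$, \eqref{eq:low} gives
\[
\Lambda\gtrsim\langle\nu t^3\rangle^{\frac12}|k|+\sqrt{\nu t}\,|\eta|,
\]
so the double integral is $\lesssim\langle\nu t^3\rangle^{-\frac12}\langle\nu t\rangle^{-\frac38}$. This proves \eqref{eq:ED} for $p=\infty$. Interpolation with the $L^1$ bound gives the other cases.
\end{proof}

\section{Estimates of the linear part}\label{sec:lin}

\begin{Lem}\label{lem:prod}
Let $p,p_1,p_2\in\{1,2,\infty\}$ with $\frac1p=\frac1{p_1}+\frac1{p_2}$. Then
\begin{gather}
\|fg\|_{W^p}\lesssim\|f\|_{W^{p_1}}\|g\|_{W^{p_2}},\qquad
\|fg\|_{\widetilde W^p}\lesssim\|f\|_{W^{p_1}}\|g\|_{\widetilde W^{p_2}},\label{eq:prod}\\
\|fg\|_Y\lesssim\|f\|_{W^\infty}\|g\|_Y,\qquad
\|\sqrt\nu\,\nabla_Lf\|_{W^2}\le\|f\|_X,\label{eq:prod2}\\
\|\pa_vf\|_{W^1}\lesssim L\|f/\kappa\|_{W^\infty},\qquad
\|\tau f\|_{\widetilde W^1}\lesssim\|f/\kappa\|_{W^\infty}.\label{eq:gain}
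\end{gather}
\end{Lem}

\begin{proof}
The three product estimates follow from \eqref{eq:Young}, \eqref{eq:conv}, H\"older's inequality on $(0,t)$, and
\[
e^{-r(t)|\eta-\eta'|}e^{-r(t)|\eta'|}\le e^{-r(t)|\eta|}.
\]
The bound on $\nabla_Lf$ follows from $[\nabla_Lf]_1^2\le[f]_1[\Delta_Lf]_1$. The first bound in \eqref{eq:gain} follows from \eqref{eq:CK}, and the second from $\int_0^t\theta\,ds\le\frac87t\,\theta(t)$.
\end{proof}

For $0\le s\le t$, put
\[
E(t,s)=\exp\Big(-\frac\nu2\int_s^t|\xi(s')|^2\,ds'\Big).
\]
We claim that
\begin{equation}\label{eq:theta}
E(t,s)^{\frac12}\,\theta(s)\lesssim\big(1+|\eta|^{-\frac14}\big)\,\theta(t).
\end{equation}
If $s\ge t/2$ or $\nu t\le1$, then $\theta(s)\le2\theta(t)$. Otherwise \eqref{eq:low} gives $E^{\frac12}\le e^{-c\nu t\eta^2}\lesssim(\nu t\eta^2)^{-\frac18}$, and the claim follows.

\begin{Lem}\label{lem:heat}
Let $\iota\in\{0,1\}$ and $(\pa_t+\iota\tau^{-1}-\nu\Delta_L)f=G$. Then, at each $(k,\eta)$,
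\begin{equation}\label{eq:Duh}
e^{\Lambda(t)}|\hat f(t)|\le2E(t,0)e^{\sigma|k|}|\hat f(0)|+2\int_0^tE(t,s)e^{\Lambda(s)}|\hat G(s)|\,ds .
\end{equation}
If $f(0)=0$, then $\|f\|_X\lesssim\|G\|_{W^1}$ and $\|f\|_{\widetilde X}\lesssim\|G\|_{\widetilde W^1}$.
\end{Lem}

\begin{proof}
Let $d=\Lambda(t)^2-\Lambda(s)^2$. The propagator from time $s$ to time $t$ is at most $e^{-d}$, and
\[
\Lambda(t)-\Lambda(s)\le\sqrt d\le\tfrac12(1+d).
\]
This proves \eqref{eq:Duh}. Now let $f(0)=0$. Since $\int_s^\infty\nu|\xi(t)|^2E(t,s)\,dt\le2$, integration of \eqref{eq:Duh} gives, for each $t$ and $\eta$,
\[
\sup_{s\le t}\,[f]_1(s,\eta)+\int_0^t[\nu\Delta_Lf]_1(s,\eta)\,ds\lesssim\int_0^t[G]_1(s,\eta)\,ds .
\]
Both norm estimates follow.
\end{proof}

The next lemma propagates the bound that is uniform in the horizontal frequency. It relies on the divergence form of the forcing.

\begin{Lem}\label{lem:Y}
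Let $T_i$ be a product of $i$ components of $\nabla_L$. If $f(0)=0$ and
\[
(\pa_t-\nu\Delta_L)f=\pa_v(g_1g)+\nu T_2(g_2g)+\nu T_1(g_3g),
\]
then
\[
\|f\|_Y\lesssim\big(L\|g_1/\kappa\|_{W^\infty}+\|g_2\|_{W^\infty}+\|\sqrt\nu\,g_3\|_{W^2}\big)\|g\|_Y .
\]
\end{Lem}

\begin{proof}
Put $B_i(s,\cdot)=[g_i]_1(s,\cdot)*\big(ne^{-r(s)|\cdot|}\big)$. By \eqref{eq:Young}, we have $[g_ig]_\infty\lesssim\theta(s)\|g\|_YB_i$. Then \eqref{eq:Duh} and \eqref{eq:theta} give
\[
e^{\Lambda(t)}|\hat f(t)|\lesssim\big(1+|\eta|^{-\frac14}\big)\theta(t)\,\|g\|_Y\,(I_1+I_2+I_3),
\]
where
\[
I_1=\int_0^t|\eta|B_1\,ds,\qquad I_2=\int_0^tE^{\frac12}\nu|\xi|^2B_2\,ds,\qquad I_3=\int_0^tE^{\frac12}\nu|\xi|B_3\,ds .
\]
Write $\mu=(m*n)(\eta)\,e^{-r(t)|\eta|}$. By \eqref{eq:CK},
\[
I_1\lesssim L\|g_1/\kappa\|_{W^\infty}\,\mu .
\]
Since $\int_0^tE^{\frac12}\nu|\xi|^2ds\le4$, we have $I_2\lesssim\|g_2\|_{W^\infty}\,\mu$. By the Cauchy--Schwarz and Minkowski inequalities,
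\[
I_3\le\Big(\int_0^tE\,\nu|\xi|^2ds\Big)^{\frac12}\|\sqrt\nu\,B_3\|_{L^2(0,t)}\lesssim\|\sqrt\nu\,g_3\|_{W^2}\,\mu .
\]
Finally, $(1+|\eta|^{-\frac14})\,(m*n)\lesssim n$ by \eqref{eq:conv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
We have $\hat P_\ini(k,\eta)=\hat\omega_\ini(k,\eta-k)$ and $|k|+|\eta-k|\ge\frac12(|k|+|\eta|)$. So \eqref{eq:Duh} gives
\[
e^\Lambda|\hat P^{\rm L}|\le2\ep E(t,0)e^{-\sigma|k|-2\sigma|\eta|}\lesssim\ep E(t,0)\,e^{-\sigma|k|}\langle\eta\rangle^{-3}e^{-\sigma|\eta|}.
\]
Integration in $k$ and $t$ gives the $X$ bound. The $Y$ bound follows from \eqref{eq:theta} with $s=0$.
\end{proof}

\section{Estimates of the velocity}\label{sec:vel}

The point of Proposition \ref{prop:vel} is that the bound for $U_2$ contains no logarithm. A loss there would change the threshold.

\begin{proof}[Proof of Proposition \ref{prop:vel}]
Let $Z=W^\infty\cap Y$. By Lemma \ref{lem:prod}, we have $\|fg\|_Z\lesssim\|f\|_{W^\infty}\|g\|_Z$.

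\step{Step I: Solvability.}
For $S=(S_1,S_2)\in Z$, define $U=\mathcal KS$ by
\[
\hat U_1=\frac{(\eta-k\tau)\hat S_1+k\hat S_2}{i|\xi|^2},\qquad
\hat U_2=\frac{-k\hat S_1+(\eta-k\tau)\hat S_2}{i|\xi|^2}.
\]
Then $DU_1-\pa_zU_2=S_1$, $\pa_zU_1+DU_2=S_2$ and $\|\nabla_LU\|_Z\lesssim\|S\|_Z$. Thus \eqref{eq:ell} holds if
\[
S=(P,0)+\big(\{(\mathcal KS)_2,h\},\,-\{(\mathcal KS)_1,h\}\big).
\]
By \eqref{eq:geo}, the last term has $Z$ norm $\lesssim L\|h\|_\cH\|S\|_Z$. For small $\delta_0$, a Neumann series gives a solution $S$ that is linear in $P$ and holomorphic in $h$, with
\[
\|S\|_Z+\|\nabla_LU\|_Z\lesssim\|P\|_\cP .
\]

\step{Step II: Estimate of $U_1$.}
With $k_0=\tau\eta/(1+\tau^2)$, we have
\[
|\xi|^2=(1+\tau^2)(k-k_0)^2+\frac{\eta^2}{1+\tau^2}.
\]
Therefore
\begin{equation}\label{eq:Poisson}
\int_\R\frac{dk}{|\xi|^2}=\frac\pi{|\eta|}
\end{equation}
and
\[
\int_{|k-k_0|\le1}\frac{dk}{|\xi|}\lesssim\frac1\tau\log\Big(2+\frac{\tau^2}{|\eta|}\Big)\lesssim\frac{\log(1+\tau)}\tau\cdot\frac{m(\eta)}{n(\eta)}.
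\]
For $|k-k_0|>1$ we have $|\xi|\ge\tau$. Use the $Y$ norm in the first region and the $W^\infty$ norm in the second. For every $f\in Z$, this gives
\begin{equation}\label{eq:crude}
\int_\R\frac{e^\Lambda|\hat f|}{|\xi|}\,dk\lesssim\frac{\log(1+\tau)}\tau\,m(\eta)e^{-r(t)|\eta|}\|f\|_Z .
\end{equation}
Since $|\hat U_1|\le|\hat S|/|\xi|$, the bound for $U_1$ follows.

\step{Step III: Estimate of $U_2$.}
We use $\tau|k|\le|\eta|+|\xi|$ and $\tau S_2=h_vDU_1-j\pa_vU_1$ to write
\[
\tau|\hat U_2|\le\frac{|\eta||\hat S_1|}{|\xi|^2}
+\frac{|\hat S_1|+|\widehat{h_vDU_1}|}{|\xi|}
+\frac{|\widehat{j\pa_vU_1}|}{|\xi|}.
\]
Multiply by $e^\Lambda$ and integrate in $k$. Call the three resulting terms $K_1,K_2,K_3$. It suffices to bound each by a multiple of
\[
\mu_0=\theta(t)\,m(\eta)\,e^{-r(t)|\eta|}\,\|S\|_Z .
\]

$\bullet$ By \eqref{eq:Poisson}, $K_1\le\pi[S_1]_\infty\lesssim\mu_0$.

$\bullet$ By \eqref{eq:geo}, $\|h_vDU_1\|_Z\lesssim\|S\|_Z$. Since $\tau^{-1}\log(1+\tau)\lesssim\theta$, \eqref{eq:crude} gives $K_2\lesssim\mu_0$.

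$\bullet$ For $K_3$ we use \eqref{eq:Poisson} twice. First,
\[
[\pa_vU_1]_2\le|\eta|\Big(\frac\pi{|\eta|}\Big)^{\frac12}[S]_\infty\lesssim\theta\,|\eta|^{\frac12}n\,e^{-r|\eta|}\|S\|_Z .
\]
By \eqref{eq:Young}, \eqref{eq:geo} and the last inequality in \eqref{eq:conv}, we get $[j\pa_vU_1]_2\lesssim|\eta|^{\frac12}\mu_0$. Second, by the Cauchy--Schwarz inequality,
\[
K_3\le\Big(\frac\pi{|\eta|}\Big)^{\frac12}[j\pa_vU_1]_2\lesssim\mu_0 .
\]

Hence $\|U_2/\kappa\|_{W^\infty}\lesssim\|P\|_\cP$. Steps II and III express $U$ through bounded linear and bilinear functions of $(h,S)$, which proves holomorphy. All the operations preserve real functions.
\end{proof}

\section{Estimates of the nonlinear part}\label{sec:non}

\begin{proof}[Proof of Proposition \ref{prop:non}]
We use Lemma \ref{lem:prod} and \eqref{eq:geo} throughout.

\step{Step I: Estimate of the coefficients.}
Proposition \ref{prop:vel} and the bound $\tau^{-1}\log(1+\tau)\lesssim\theta$ give
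\begin{equation}\label{eq:b}
\|U_1/\theta\|_{W^\infty}+\|U_2/\kappa\|_{W^\infty}\lesssim\|P\|_\cP,\qquad\|b/\kappa\|_{W^\infty}\lesssim N .
\end{equation}

The vector $a$ is an analytic function of $(j,h_z)$ that vanishes at the origin, and $W^\infty$ is an algebra. For small $\delta_0$ we thus have $\|a\|_{W^\infty}\lesssim LN$. The partial derivatives of $a$ with respect to $(j,h_z)$ are constants plus elements of $W^\infty$ of norm $\lesssim LN$. Note also that $\pa_v(j,h_z)=(Dh_v,\pa_zh_v)$. The chain rule and \eqref{eq:prod2} then yield
\begin{equation}\label{eq:a}
\|a\|_{W^\infty}+\|\sqrt\nu\,\nabla_La\|_{W^2}+\|\sqrt\nu\,\pa_va\|_{W^2}\lesssim LN .
\end{equation}
Consequently, for any $f\in X$,
\begin{equation}\label{eq:visc}
\begin{aligned}
\|\nu D(a\cdot\nabla_Lf)\|_{W^1}
&\lesssim\|a\|_{W^\infty}\|\nu\Delta_Lf\|_{W^1}+\|\sqrt\nu\,Da\|_{W^2}\|\sqrt\nu\,\nabla_Lf\|_{W^2}\\
&\lesssim LN\|f\|_X .
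\end{aligned}
\end{equation}

\step{Step II: Estimate of $P'-P^{\rm L}$.}
This function solves \eqref{eq:P'} with zero data. By \eqref{eq:gain} and \eqref{eq:b}, $\|\pa_v(bP)\|_{W^1}\lesssim LN^2$. Together with \eqref{eq:visc} and Lemma \ref{lem:heat}, this gives $\|P'-P^{\rm L}\|_X\lesssim LN^2$.

For the $Y$ norm, write the right side of \eqref{eq:P'} as
\[
-\pa_v(bP)+\nu D\nabla_L\cdot(aP)-\nu D\big((\nabla_L\cdot a)P\big).
\]
Lemma \ref{lem:Y}, \eqref{eq:b} and \eqref{eq:a} give $\|P'-P^{\rm L}\|_Y\lesssim LN^2$.

\step{Step III: Estimate of $\tau h'$.}
Put $N_1=\|P\|_\cP+LN^2$ and $G_0=U_2-U_1/\tau-bh_v$. By \eqref{eq:b}, $\|G_0/\kappa\|_{W^\infty}\lesssim N_1$. Equation \eqref{eq:h'} can be written as
\[
(\pa_t-\nu\Delta_L)(\tau h')=\tau G_0+\nu a\cdot\nabla_LD(\tau h).
\]
By Lemma \ref{lem:heat}, \eqref{eq:prod} and \eqref{eq:gain},
\begin{equation}\label{eq:tauh}
\|\tau h'\|_{\widetilde X}\lesssim\|G_0/\kappa\|_{W^\infty}+\|a\|_{W^\infty}\|\tau h\|_{\widetilde X}\lesssim N_1 .
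\end{equation}

\step{Step IV: Estimate of $h'_v$.}
Differentiating \eqref{eq:h'} in $v$ gives
\[
\big(\pa_t+\tau^{-1}-\nu\Delta_L\big)h'_v=\pa_vG_0+\nu a\cdot\nabla_LDh_v+\nu\,\pa_va\cdot\nabla_Lj .
\]
By \eqref{eq:gain}, the first term has $W^1$ norm $\lesssim LN_1$. By \eqref{eq:a}, the other two have $W^1$ norm $\lesssim(LN)^2$. Hence $\|h'_v\|_X\lesssim LN_1$.

\step{Step V: Estimate of $Dh'$.}
Here incompressibility is needed, since $DG_0$ cannot be estimated term by term. We have $G_0=U_2-b(1+h_v)+h/\tau$. The identity \eqref{eq:id} holds for $U=U[h,P]$, so
\[
DG_0=h_z+\frac j\tau-\pa_v(bJ)=\frac{h_v}\tau-\pa_v(bJ)=-\pa_v\Big(\frac{U_1}\tau+bj\Big).
\]
Moreover, $D(\pa_t+\tau^{-1})h'=\pa_tDh'+h'_v/\tau$. Applying $D$ to \eqref{eq:h'}, we obtain
\[
(\pa_t-\nu\Delta_L)Dh'=-\pa_v\Big(\frac{h'+U_1}\tau+bj\Big)+\nu D(a\cdot\nabla_Lj).
\]
By \eqref{eq:b} and \eqref{eq:tauh}, the expression under $\pa_v$, divided by $\kappa$, has $W^\infty$ norm $\lesssim N_1$. Then \eqref{eq:gain}, \eqref{eq:visc} and Lemma \ref{lem:heat} give
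\[
\|Dh'\|_X\lesssim LN_1+(LN)^2\lesssim LN_1 .
\]

\step{Step VI: Collecting the estimates.}
Steps III--V show that $\|h'\|_\cH\lesssim N_1$, and Step II gives the bound for $P'$. Every term above is a bounded multilinear expression in $h$, $P$, $U[h,P]$ and convergent power series in $(j,h_z)$. Therefore $\Gamma$ is holomorphic.
\end{proof}

\section{Sharpness of the threshold}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In this proof the constants depend only on $\phi$. The velocity $(y,0)+u$ grows at most linearly, so standard weighted estimates show that $\omega(t)$ remains a Schwartz function. This justifies the integrations by parts below. Moreover $\omega\ge0$, the mass $M=\int\omega=\ep\int\phi$ is conserved, and $\|\omega(t)\|_{L^p}\le\ep\|\phi\|_{L^p}$.

\step{Step I: Estimate of the Hamiltonian.}
Let $\psi(\zeta)=\frac1{2\pi}\int\log|\zeta-\zeta'|\,\omega(\zeta')\,d\zeta'$, and set
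\[
\Psi=\frac{y^2}2+\psi,\qquad H(t)=\frac12\int y^2\omega+\frac12\int\psi\,\omega .
\]
The full velocity is $(\pa_y\Psi,-\pa_x\Psi)$, so advection does not contribute to the derivative of $H$:
\[
\frac{dH}{dt}=\int\Psi\,\pa_t\omega=\nu\int\omega\,\Delta\Psi=\nu\big(M+\|\omega\|_{L^2}^2\big)\le C\nu\ep .
\]
Since $H(0)\le C\ep$ and $\int y^2\omega\ge0$, it follows that, for $t\le\nu^{-1}$,
\begin{equation}\label{eq:logE}
\iint\log|\zeta-\zeta'|\,\omega(t,\zeta)\,\omega(t,\zeta')\,d\zeta\,d\zeta'\le4\pi H(t)\le C\ep .
\end{equation}

\step{Step II: Concentration in a disc.}
For $R\ge1$, let $Q$ be the supremum of $\int_B\omega(t)$ over all discs $B$ of radius $R$. For every $\zeta$,
\[
\int\log|\zeta-\zeta'|\,\omega(t,\zeta')\,d\zeta'\ge(M-Q)\log R-\frac\pi2\|\omega(t)\|_{L^\infty}.
\]
With \eqref{eq:logE}, this gives $M(M-Q)\log R\le C\ep$. Take $R=e^{K_1/\ep}$, with $K_1=K_1(\phi)$ large. Then $Q\ge\frac23M$, so some disc $B$ of radius $R$ carries mass at least $M/2$.

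The Cauchy--Schwarz inequality on $B$ and Stokes' theorem give, respectively,
\[
\frac M2\le\sqrt\pi\,R\,\|\omega(t)\|_{L^2},\qquad\frac M2\le2\pi R\,\|u(t)\|_{L^\infty}.
\]
Both norms are thus at least $M/(4\pi R)$. For a suitable $K=K(\phi)$, this is at least $e^{-K/\ep}$ for all $0<\ep\le1$.
\end{proof}

\end{document}
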